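\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\po}{\partial}
\newcommand{\ga}{\alpha}
\newcommand{\gc}{\gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Subsonic Euler Flows past a Body in Space]
{Subsonic Flows for the Full Euler Equations past a Three-Dimensional Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady rotational flows past a smooth body in $\R^3$, with
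no symmetry assumed. For every body and every subcritical Mach number
we construct subsonic solutions of the full Euler equations whose
upstream state is an area-preserving rearrangement of a given round
jet. The Mach number varies little across the jet, while velocity and
density may vary by any amount. The system is reduced to a div--curl
problem in which the action of a streamline replaces the stream
function. We also prove that, unlike in the plane, the upstream state
itself cannot be prescribed. If the incoming total pressure has no
critical point, no classical flow passes any smooth body, whatever is
allowed downstream. If a subsonic upstream Mach number has a single
unbounded regular contour, every decaying disturbance vanishes.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with steady flows of a polytropic gas in three space
dimensions. They obey the full Euler equations
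\begin{equation}\label{euler}
\left\{\begin{aligned}
&\nabla\cdot(\rho u)=0,\\
&\nabla\cdot(\rho u\otimes u)+\nabla p=0,\\
&\nabla\cdot\big(\rho u(E+p/\rho)\big)=0,
\end{aligned}\right.
\qquad E=\frac{|u|^2}{2}+\frac{p}{(\gc-1)\rho},
\end{equation}
for the velocity $u$, the pressure $p>0$ and the density $\rho>0$, with
$\gc>1$. We write $U=(u,p,\rho)$, $c=\sqrt{\gc p/\rho}$ and $M=|u|/c$.
Subsonic states are those with $M<1$.

Subsonic potential flows past a body were constructed in the plane by
Shiffman \cite{shiffman} and Bers \cite{bers}, and in space by
Finn--Gilbarg \cite{fg} and Dong--Ou \cite{do}. For the full system,
J.~Chen \cite{chen} prescribed a small perturbation of a slow uniform
stream at infinity and found a subsonic flow above an asymptotically
flat curve. Chen--Du--Xie--Xin \cite{cdxx} admitted large vorticity
under a convexity condition, and Chen--Xin--Zang \cite{cxz} treated an
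airfoil with a vortex line. Recently Wang--Wang--Wang \cite{www} solved
the problem for a class of round jets and coaxial bodies of revolution.
All these rotational results rest on a stream function. Without
symmetry, rotational flows have been constructed in bounded ducts
\cite{alber,cx}. Past a general body, the only ones known to us come
from potential flows by the substitution of Munk and Prim \cite{mp},
and have constant total pressure.

Our body is an arbitrary smooth one. We show that the problem as posed
in \cite{chen,cdxx,www}, with a given nonconstant upstream state
$U_\infty$, then has in general no solution, however weak the shear
(Theorems \ref{thm-none} and \ref{thm-open}). It becomes solvable if
$U_\infty$ is given only up to an area-preserving rearrangement, so
that the body may choose the shape of its contours (Theorems
\ref{thm-main} and \ref{thm-jet}).

Both facts come from one quantity. The \emph{action} $A$ of a streamline
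is the time integral of the squared velocity disturbance. We prove that
the streamwise vorticity gained along a streamline is exactly the
Jacobian of $A$ and of a function of the total pressure. Hence the
disturbance can decay only if the total pressure is locally a function
of $A$. We take this function as the datum, as one takes the Bernoulli
function of the stream function in the plane. The action also disposes
of stagnation points and streamline topology, the difficulties raised
in \cite[Remark 6.1]{chen}: a bound on $A$ forces a streamline to pass
the body in bounded time.

Several ideas are borrowed. For a potential flow, $A$ is the drift of
Darwin \cite{darwin}. Lighthill \cite{lighthill}, and Eames--Hunt
\cite{eh} for density gradients, found by formal first-order expansions
that the trailing vorticity is proportional to the gradient of the
drift and is singular behind a blunt body. Identity \eqref{bracket} and
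Theorem \ref{thm-none} are exact versions of these observations. Our
normalization of the velocity is that of \cite{mp}. Prescribing an
invariant as a function of an integral along field lines is the device
by which Lortz \cite{lortz} built toroidal plasma equilibria.

Section 2 formulates the problem and states the theorems. Section 3
reduces \eqref{euler} and derives the vorticity identity. Section 4
estimates the action and a linear elliptic problem, and Section 5
constructs the flows. The two nonexistence theorems are proved in
Sections 6 and 7.

\section{Formulation of the Problem and Main Results}

We write $x=(x_1,x')$, $u=(u_1,u')$, $e_1=(1,0,0)$, $\la x\ra=1+|x|$ and
$\{\phi,\psi\}=\po_2\phi\,\po_3\psi-\po_3\phi\,\po_2\psi$. Fix
$\ga\in(0,1)$. For a function on a domain $\Om$, or on $\R^3$, put
\[
\|z\|_{j,\ga;(\beta)}=\sup_{x\in\Om}\ \la x\ra^{\beta}
\|z\|_{C^{j,\ga}(\Om\cap B_1(x))}.
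\]
We abbreviate $\|z\|_1=\|z\|_{1,\ga;(2)}$ and
$\|z\|_0=\|z\|_{0,\ga;(3/2)}$.

A \emph{body} $K$ is the closure of a nonempty bounded open set with
smooth boundary, such that $\Om=\R^3\setminus K$ is connected. With
$\nu$ the unit normal, the boundary condition is
\begin{equation}\label{slip}
u\cdot\nu=0\quad\text{on }\po\Om.
\end{equation}

Fix the ambient pressure $p_0>0$ and define
\begin{equation}\label{invariants}
\begin{gathered}
r=(p/p_0)^{1/\gc},\qquad h(p)=\int_{p_0}^p(s/p_0)^{-1/\gc}\,ds,\\
\rho_*=\rho/r,\qquad q^2=|u|^2+2h(p)/\rho_*,\qquad k=\rho_*q^2.
\end{gathered}
\end{equation}
Thus $\rho_*$ and $q$ are the density and speed that a particle would
have at pressure $p_0$. They are functions of the entropy and the
Bernoulli function, so they are constant on streamlines. One checks that
\[
k=2h(P),\qquad P=p\Big(1+\frac{\gc-1}{2}M^2\Big)^{\gc/(\gc-1)},
\]
where $P$ is the total pressure, and that $k=\gc p_0M^2$ where $p=p_0$.
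On the invariant open set $\{k>0\}$ we take $q>0$ and put
\[
w=u/q,\qquad v=w-e_1 .
\]
The \emph{action} of a streamline, parametrized by $dX/dt=w(X)$, is
\[
A=\int_{-\infty}^{\infty}|v(X(t))|^2\,dt\in[0,\infty].
\]

The upstream state is a $C^1$ parallel flow
\[
U_\infty(y)=\big(u_\infty(y)e_1,\,p_0,\,\rho_\infty(y)\big),\qquad y\in\omega,
\]
with Mach number $M_\infty(y)$. For a body $\omega=\R^2$. In Theorem
\ref{thm-open}, $\omega$ may be any connected open subset of $\R^2$; a
half plane corresponds to wind over a landscape. Let
\[
\mathcal O_{d,R}=\{x:\ |x|>R,\ \dist(x',\R^2\setminus\omega)>d\}.
\]
We call $U$ \emph{localized} if $U(x_1,y)\to U_\infty(y)$ as
$x_1\to-\infty$ for $y\in\omega$, and there is $\beta>1$ with the
following property. For each $d>0$ there are $R,C$ such that
$\mathcal O_{d,R}\subset\Om$ and, in $\mathcal O_{d,R}$,
\begin{equation}\label{loc}
\begin{gathered}
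C^{-1}\le\rho,\,u_1\le C,\qquad|\nabla U|\le C,\\
|u'|+|\nabla u'|+|p-p_0|+|\nabla p|\le C|x|^{-\beta}.
\end{gathered}
\end{equation}
The downstream state may differ from $U_\infty$.

Our background is the potential flow of \cite{fg,do}. For each body
there is a critical number $M_{cr}\in(0,1]$ such that, for
$0<M_0<M_{cr}$, there is a smooth, uniformly subsonic potential flow
with Mach number $M_0$ at infinity. In our notation it has
\begin{equation}\label{potential}
k\equiv k_0=\gc p_0M_0^2,\qquad w=w_0=e_1+\nabla\varphi_0,\qquad
\|\nabla\varphi_0\|_1<\infty .
\end{equation}
(The decay of $\nabla\varphi_0$ is proved in \cite{fg}, and passes to
derivatives by interior estimates.)

\begin{theorem}\label{thm-main}
Let $K$ be a body, $0<M_0<M_{cr}$ and $0<b_0<b$. There are
$\ve_0,\eta,C>0$ with the following property. Let $f$ and $\varrho>0$ be
$C^{1,\ga}$ functions, constant on $[0,b_0]$ and on $[b,\infty]$, with
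$f(0)=0$ and $\|f\|_{C^{1,\ga}}\le\ve_0$. Then \eqref{euler},
\eqref{slip} has a localized, uniformly subsonic solution
$U\in C^{1,\ga}(\overline\Om)$ such that
\begin{equation}\label{law}
k=k_0\big(1+f(A)\big),\qquad\rho_*=\varrho(A)
\end{equation}
on every streamline, and $\|w-w_0\|_1\le C\|f\|_{C^{1,\ga}}$. Every
positive number is the action of a streamline coming from upstream.

If $\Om$ is simply connected, $U$ is the only solution of
\eqref{euler}, \eqref{slip}, \eqref{law} with $\|w-w_0\|_1\le\eta$ and
$\curl w=0$ on $\{A=\infty\}$.
\end{theorem}

\begin{remark}
The total pressure is nonconstant whenever $f\not\equiv0$. No smallness
is asked of $\varrho$, so the vorticity and the entropy variation can be
large. A constant $\varrho$ gives rotational isentropic flows.
Proposition \ref{prop-nec} shows that the first relation in \eqref{law}
is necessary, locally and away from critical points of $A$.
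\end{remark}

The data can also be given without reference to the action.

\begin{theorem}\label{thm-jet}
Let $K$ be a body and $0<M_0<M_{cr}$. There is a locally finite subset
$\mathcal E$ of $(0,\infty)$ with the following property. Let $m$ and
$\hat\rho>0$ be smooth functions on $[0,\infty)$ whose derivatives have
compact support in $(0,\infty)\setminus\mathcal E$, with $m=0$ near
infinity. For all small $|\ve|$, problem \eqref{euler}, \eqref{slip} has
a localized, uniformly subsonic solution in $C^{1,\ga}(\overline\Om)$ for
which the map $y\mapsto(M_\infty^2(y),\rho_\infty(y))$ is
equimeasurable with the round jet
\[
y\mapsto\Big(M_0^2\big(1+\ve m(\pi|y|^2)\big),\ \hat\rho(\pi|y|^2)\Big).
\]
\end{theorem}

We turn to prescribed upstream states. The next theorem assumes no
smallness, no bound on the Mach number, no decay, and nothing about the
wake or the streamline topology.

\begin{theorem}\label{thm-none}
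Let $K\subset\{L_-<x_1<L_+\}$ be a body, and let
$S=\overline\Om\cap\{L_-\le x_1\le L_+\}$. There is no solution
$U\in C^1(S)$ of \eqref{euler}, \eqref{slip} such that
\begin{enumerate}
\item $u_1>0$ on the planes $x_1=L_\pm$, and outside a compact set
$u_1>0$ and $|u'|\le Cu_1$;
\item the restriction of $P$ to the plane $x_1=L_-$ has no critical point.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $U\to U_\infty$ upstream, that \eqref{loc} holds just for
$x_1\le L_+$, and that $u_1>0$ on $x_1=L_+$. If $M_\infty$ has no
critical point, then (1) and (2) hold for very negative $L_-$, by
\eqref{label} below. So a stream with $M_\infty=M_0+\ve\tanh x_3$,
$\ve\ne0$, cannot pass any body as a classical flow.
\end{remark}

An \emph{open contour} of $M_\infty$ is a regular $C^1$ curve
$\Gamma:[0,\infty)\to\omega$ that tends to infinity, stays at a positive
distance from $\R^2\setminus\omega$, and along which $M_\infty$ is
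constant and $\nabla M_\infty\neq0$.

\begin{theorem}\label{thm-open}
Let $\Om\subset\R^3$ be a domain with locally Lipschitz boundary. Let
$U\in C^1(\Om)\cap C(\overline\Om)$ be a localized solution of
\eqref{euler} that satisfies \eqref{slip} almost everywhere. If
$M_\infty<1$ in $\omega$ and $M_\infty$ has one open contour, then
$\R\times\omega\subset\Om$ and $U=U_\infty$ in $\R\times\omega$.
\end{theorem}

\begin{remark}
Thus there is neither a body nor a hill, even one with edges. In
particular, the upstream states of Theorem \ref{thm-main} admit no
localized flow once an arbitrarily weak and arbitrarily distant plane
shear layer is added to them.
\end{remark}

\section{Reduction to a Div--Curl System}

By \eqref{invariants}, Bernoulli's law takes the form
\begin{equation}\label{bern}
h(p)=\tfrac12k\,(1-|w|^2).
\end{equation}

\begin{lemma}\label{lem-red}
Let $w$, $k>0$, $q>0$ and $p>0$ be $C^1$ and satisfy \eqref{bern} and
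$w\cdot\nabla k=w\cdot\nabla q=0$. Then $u=qw$, $p$ and $\rho=rk/q^2$
solve \eqref{euler} if and only if
\begin{equation}\label{red}
\nabla\cdot(rw)=0,\qquad\curl(kv)\times w=-\tfrac12|v|^2\nabla k.
\end{equation}
Every $C^1$ solution of \eqref{euler} has this form in $\{k>0\}$.
\end{lemma}

\begin{proof}
Since $\rho u=(k/q)rw$, the mass equation is $\nabla\cdot(rw)=0$. The
function $E+p/\rho=q^2/2+\gc p_0/((\gc-1)\rho_*)$ is constant on
streamlines, so the energy equation follows from the mass equation. The
momentum equation divided by $r$ is $k(w\cdot\nabla)w+\nabla h=0$. By
\eqref{bern},
\begin{align*}
\curl(kv)\times w&=k(w\cdot\nabla)w-(w\cdot v)\nabla k-\tfrac12k\nabla|w|^2\\
&=k(w\cdot\nabla)w+\nabla h+\big(\tfrac12(|w|^2-1)-w\cdot v\big)\nabla k,
\end{align*}
and the last coefficient is $-|v|^2/2$. The final assertion restates
\eqref{invariants}.
\end{proof}

Take a closed $C^1$ curve $\mathcal C_0$ in $\{k>0\}$. Move its points
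along $w$, for a time that is a $C^1$ function of the point, to a curve
$\mathcal C_1$. Let $A_{01}$ be the integral of $|v|^2dt$ along the way.
Stokes' formula on the swept surface and \eqref{red} give
\begin{equation}\label{circ}
\oint_{\mathcal C_1}kv\cdot dx-\oint_{\mathcal C_0}kv\cdot dx
=-\frac12\oint_{\mathcal C_0}A_{01}\,dk .
\end{equation}
Here and below Stokes' formula is used for $C^1$ forms and $C^1$ maps,
where it holds by approximation.

Where $w_1>0$, we measure the streamwise vorticity by
\[
g=\frac{e_1\cdot\curl(kv)}{rw_1}.
\]
Suppose a streamline joins two planes $x_1=\mathrm{const}$, with $w_1>0$
at its ends. Nearby streamlines define a $C^1$ map $\Pi$ between the
planes, which preserves the flux $rw_1\,dx'$. Applying \eqref{circ} to
small circles in the first plane, we obtain there
\begin{equation}\label{bracket}
g\circ\Pi-g=-\frac{\{A_{01},k\}}{2rw_1}.
\end{equation}
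Letting the planes approach each other gives, along streamlines,
\begin{equation}\label{gode}
\frac{dg}{dx_1}=-\frac{\{|v|^2/w_1,\,k\}}{2rw_1}\qquad\text{where }w_1>0.
\end{equation}

Now let $U$ be localized. For large $R$, the functions $q,k$ are bounded
below in $\mathcal O_{d,R}$ and have bounded gradients. From $v'=u'/q$
and $w_1=(1-2h/k-|v'|^2)^{1/2}$ we get
\begin{equation}\label{vdecay}
|v|+|\nabla v|+|g|\le C|x|^{-\beta}\quad\text{in }\mathcal O_{d,R}.
\end{equation}
Streamlines there solve $dY/dx_1=v'/w_1$. The right side and its
gradient are integrable in $x_1$. So each $y\in\omega$ is the limit at
$x_1=-\infty$ of exactly one streamline $Y(x_1,y)$, whose \emph{label}
we call $y$. Moreover
\begin{equation}\label{label}
\begin{gathered}
Y(x_1,\cdot)-\mathrm{id}\to0\ \text{ in }C^1\quad(x_1\to-\infty),\\
k=k_\infty(y):=\gc p_0M_\infty^2(y),\qquad rw_1\det\nabla_yY=1.
\end{gathered}
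\end{equation}
The convergence is uniform at any fixed distance from
$\R^2\setminus\omega$.

\begin{proposition}\label{prop-nec}
Let $U$ be a localized solution. Suppose the streamline with label $y$
stays in $\Om$ and finally runs to $x_1=+\infty$ inside some
$\mathcal O_{d,R}$. Then the action is a $C^1$ function of the label
near $y$, and $\{A,k_\infty\}=0$ there.
\end{proposition}

\begin{proof}
By \eqref{vdecay} and Gronwall's inequality, nearby streamlines behave
in the same way, and $\nabla_yY$ is bounded for large $|x_1|$. Hence the
action $A_L$ between the planes $x_1=\pm L$ converges to $A$ in $C^1$
near $y$. By \eqref{bracket} and \eqref{label},
$\{A_L,k_\infty\}=2g|_{x_1=-L}-2g|_{x_1=L}$, which tends to zero.
\end{proof}

\section{Estimates for the Action and a Linear Problem}

In the first lemma, $v$ is any vector field on $\R^3$ with
$\|v\|_1\le N$, and $X(t,x)$ is the flow of $e_1+v$. Let $A_-(x)$ and
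$A_+(x)$ be the integrals of $|v(X(t,x))|^2$ over $t<0$ and $t>0$, so
that $A=A_-+A_+$. Fix a smooth function $\chi(x_1)$ equal to $0$ for
$x_1\le-1$ and to $1$ for $x_1\ge1$. Where $A<\infty$, put
\[
\tilde A=A_--\chi A=(1-\chi)A_--\chi A_+ .
\]
We also vary the field, replacing $v$ by $v+\theta z$ with
$\|z\|_1<\infty$. A dot denotes $\po_\theta$.

\begin{lemma}\label{lem-action}
The action is a continuous function of $(\theta,x)$ with values in
$[0,\infty]$, and $A,A_\pm$ are $C^1$ where $A$ is finite. At $\theta=0$
the following hold.
\begin{enumerate}
\item $A(x)\le C|x'|^{-3}$ for $|x'|\ge C$, where $C=C(N)$.
\item If $A(x)\le b$, then $X_1(t,x)\to\pm\infty$ as $t\to\pm\infty$, and
on $B=B_\delta(x)$
\begin{align*}
\|A\|_{C^{1,\ga}(B)}+\la x_1\ra^{2}\|\tilde A\|_{C^{1,\ga}(B)}&\le C,\\
\|\dot A\|_{C^{\ga}(B)}+\la x_1\ra^{2}\|\dot{\tilde A}\|_{C^{\ga}(B)}&\le C\|z\|_0,
\end{align*}
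where $\delta,C>0$ depend only on $N,b,\ga$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A(x)\le b$ and write $X(t)=X(t,x)$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{cs}
|X_1(t)-X_1(t')-(t-t')|\le(b|t-t'|)^{1/2}\le\tfrac12(|t-t'|+b).
\end{equation}
So $X_1$ runs from $-\infty$ to $+\infty$. If $X_1(t_0)=0$, then
$\la t-t_0\ra\le C\la X(t)\ra$. Therefore
\[
\int_\R\|v\|_{C^{1,\ga}(B_1(X(t)))}\,dt\le C,\qquad
\int_\R\|z\|_{C^{\ga}(B_1(X(t)))}\,dt\le C\|z\|_0 .
\]
By Gronwall's inequality, for small $\delta$ and $\theta$ the
trajectories starting in $B$ stay within distance $1/2$ of $X(t)$ for
all $t$. At $\theta=0$ their derivatives solve
\[
\po_t\nabla X=\nabla v(X)\nabla X,\qquad
\po_t\dot X=\nabla v(X)\dot X+z(X).
\]
Gronwall's inequality in $C^\ga(B)$ bounds $\nabla X$ by $C$ and $\dot X$
by $C\|z\|_0$, uniformly in $t$. Consequently the integrand of the
action has $C^{1,\ga}(B)$ norm at most $C\la X(t)\ra^{-4}$, and its
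$\theta$-derivative has $C^\ga(B)$ norm at most
$C\|z\|_0\la X(t)\ra^{-7/2}$. The same bounds hold for small $\theta$.
Integration gives the $C^1$ regularity and the estimates for $A$.

If $x_1\le1$, then \eqref{cs} gives $\la x_1\ra+|t|\le C\la X(t)\ra$ for
$t\le0$. So the bounds for $A_-$ gain a factor $\la x_1\ra^{-5/2}$. The
same is true of $A_+$ if $x_1\ge-1$. This proves (2). As a supremum of
continuous functions, $A$ is lower semicontinuous, so it is also
continuous where it is infinite.

Finally let $|x'|$ be large. As long as $|X'(t)-x'|\le1$ we have
$dX_1/dt\ge1/2$, and hence $\int|v|\,dt\le C/|x'|<1$. Thus the bound on
$X'$ persists for all $t$, and (1) follows.
\end{proof}

By \eqref{bern}, the mass flux $rw$ is a smooth function $J(k,w)$ near
the range of $(k_0,w_0)$, and $J(k,e_1)=e_1$ for all $k$. The matrix
\[
a_0=\po_wJ(k_0,w_0)=r\big(I-c^{-2}u\otimes u\big),
\]
evaluated on the potential flow, is symmetric and uniformly positive.
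It has a limit $a_\infty$ at infinity, and $\|a_0-a_\infty\|_1<\infty$.
Given fields $G$ on $\R^3$ and $H$ on $\Om$, consider
\begin{equation}\label{lin}
\begin{gathered}
z=\nabla\varphi+G,\qquad\nabla\cdot(a_0z+H)=0\ \text{ in }\Om,\\
(a_0z+H)\cdot\nu=0\ \text{ on }\po\Om .
\end{gathered}
\end{equation}
We seek $\varphi$ in
$\dot H^1(\Om)=\{\varphi\in L^6:\nabla\varphi\in L^2\}$. The data will be
concentrated near the $x_1$-axis, so we use the weight
$\mu_\beta(x)=\la x\ra^{-\beta}\la x'\ra^{-1}$.

\begin{lemma}\label{lem-lin}
Let $1<\beta\le2$. Suppose that the $C^\ga$ norms of $G$ and $H$ on each
ball $B_1(x)$ are at most $\mu_\beta(x)$. Then \eqref{lin} has a unique
weak solution, and $\|z\|_{0,\ga;(\beta)}\le C$. If $\curl G$ and
$\nabla H$ obey the same bound, then $\|z\|_{1,\ga;(\beta)}\le C$.
\end{lemma}

\begin{proof}
Since $\mu_\beta\in L^2$, the Lax--Milgram theorem gives a unique
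$\varphi$, with $\|\nabla\varphi\|_{L^2}\le C$. The local Schauder
estimates for conormal problems in divergence form give
$\|\nabla\varphi\|_{0,\ga;(0)}\le C$.

Let $\zeta$ be smooth, zero near $K$ and one near infinity, and let
$Q_0=(a_0-a_\infty)\nabla\varphi+a_0G+H$. In $\R^3$ we have
\[
\nabla\cdot\big(a_\infty\nabla(\zeta\varphi)\big)
=\nabla\cdot Q+\nabla\zeta\cdot(a_\infty\nabla\varphi+Q_0),\qquad
Q=\varphi\,a_\infty\nabla\zeta-\zeta Q_0 .
\]
As $\nabla(\zeta\varphi)\in L^2$, it is represented by the fundamental
solution of the operator on the left. For large $|x|$ this yields
\begin{equation}\label{repr}
\|\nabla\varphi\|_{C^\ga(B_1(x))}\le C\Big(\|Q\|_{C^\ga(B_3(x))}
+\int\frac{|Q(\xi)|}{\la x-\xi\ra^{3}}\,d\xi+\la x\ra^{-2}\Big).
\end{equation}
For $1\le\sigma\le2$,
\[
\int\la x-\xi\ra^{-3}\mu_\sigma(\xi)\,d\xi\le C\la x\ra^{-\sigma}.
\]
Indeed, the region $|\xi|<|x|/2$ contributes at most
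$C\la x\ra^{-3}\la x\ra^{3-\sigma}$. The rest contributes at most
$C\la x\ra^{-\sigma}\int_{\R^2}\la x'-\xi'\ra^{-2}\la\xi'\ra^{-1}d\xi'$,
and this integral is bounded by H\"older's inequality with exponents
$3/2$ and $3$. At first the local norms of $Q$ are $O(\mu_1)$, so
\eqref{repr} gives $\|\nabla\varphi\|_{0,\ga;(1)}\le C$. They are then
$O(\mu_\beta)$, and \eqref{repr} gives the first estimate.

For the second, let $\zeta_x$ be a standard cutoff equal to one on
$B_2(x)$. Put $Z=\curl(-\Delta)^{-1}\curl(\zeta_xG)$. Then
$\|Z\|_{C^{1,\ga}(B_2(x))}\le C\mu_\beta(x)$, and $G-Z$ is a gradient in
$B_2(x)$. So $z-Z$ is the gradient of a solution of the conormal problem
with $C^{1,\ga}$ datum $a_0Z+H$. Its supremum is $O(\la x\ra^{-\beta})$,
and the local $C^{2,\ga}$ estimate finishes the proof.
\end{proof}

\section{Construction of the Subsonic Flows}

For small $\eta>0$ let
\[
\Sigma=\{z\in C^{1,\ga}(\overline\Om;\R^3):\ \|z\|_1\le\eta,\ \
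z\cdot\nu=0\text{ on }\po\Om\}.
\]
This set is convex, and compact for the norm $\|\cdot\|_0$. Given
$z\in\Sigma$, put $v=\nabla\varphi_0+z$ and $w=e_1+v$. We extend $v$ to
$\R^3$ by a fixed linear operator that is bounded in both norms. The
flow of $w$ preserves $\Om$ and $K$. By Lemma \ref{lem-action},
$A=\infty$ on $K$ and $A\to0$ as $|x'|\to\infty$. Being continuous, $A$
takes every positive value in $\Om$.

Let $f$ be as in Theorem \ref{thm-main}, with norm $\ve$, and let
$F(\lambda)=\int_0^\lambda sf'(s)\,ds$. Define
\begin{equation}\label{GH}
\begin{aligned}
k&=k_0(1+f(A)),\\
G&=-f(A)\,v+\tfrac12\chi'F(A)\,e_1-\tfrac12\tilde A\,\nabla f(A),\\
H&=J(k,w)-J(k_0,w_0)-a_0z .
\end{aligned}
\end{equation}
Here $\nabla f(A)$ is the gradient of the composite function. Products
containing a derivative of $f(A)$ are taken to be zero on the open set
$\{A>b\}$, where $f(A)$ is constant. Let $T_fz$ be the solution of
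\eqref{lin} with these data.

\begin{lemma}\label{lem-map}
For small $\eta,\ve$ and $z,z^0,z^1\in\Sigma$, the field $T_fz$ is
tangent to $\po\Om$, and
\[
\|T_fz\|_1\le C(\ve+\|z\|_1^2),\qquad
\|T_fz^1-T_fz^0\|_0\le C(\ve+\eta)\|z^1-z^0\|_0 .
\]
The constant $C$ is independent of $\eta$ and $f$.
\end{lemma}

\begin{proof}
{\bf Part 1.} By Lemma \ref{lem-action}, $f(A)$ and $F(A)$ vanish outside
a fixed tube $|x'|\le C$, and their $C^{1,\ga}(\R^3)$ norms are at most
$C\ve$. In the sense of distributions,
\[
\curl\big(\tilde A\,\nabla f(A)\big)=\nabla\tilde A\times\nabla f(A),
\]
so no second derivative of $A$ occurs. Hence the local $C^\ga$ norms of
$G$ and $\curl G$ are at most $C\ve\mu_2$.

Since $\po_kJ(k,e_1)=0$, the difference $J(k,w)-J(k_0,w)$ has local
$C^{1,\ga}$ norm $O(\ve\la x\ra^{-2})$, and it is supported in the tube.
The remainder of $H$ is quadratic in $z$ and has local $C^{1,\ga}$ norm
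$O(\|z\|_1^2\la x\ra^{-4})$. Lemma \ref{lem-lin} gives the first
estimate.

On $\po\Om$ we have $w_0\cdot\nu=0$, so $a_0\nu$ is a positive multiple
of $\nu$. It follows that $H\cdot\nu=0$, and then that
$T_fz\cdot\nu=0$.

{\bf Part 2.} Put $\dot z=z^1-z^0$ and evaluate \eqref{GH} along
$z^0+\theta\dot z$, $0\le\theta\le1$. Write $\phi=f(A)$. As distributions
in $(\theta,x)$,
\[
\po_\theta(\tilde A\nabla\phi)=\nabla(\tilde A\dot\phi)
+\dot{\tilde A}\,\nabla\phi-\dot\phi\,\nabla\tilde A .
\]
Integrating in $\theta$ and using Lemma \ref{lem-action}, we find
\[
G^1-G^0=\hat G-\tfrac12\nabla\int_0^1\tilde A\dot\phi\,d\theta,
\]
where $\hat G$ has local $C^\ga$ norm at most
$C\ve\|\dot z\|_0\,\mu_{3/2}$. The integral belongs to $L^6$, and its
gradient belongs to $L^2$ by this very identity. So it can be absorbed
in $\varphi$. Next,
\[
\dot H=\big(\po_wJ(k,w)-a_0\big)\dot z+k_0\dot\phi\,\po_kJ(k,w)
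\]
has local $C^\ga$ norm at most $C(\ve+\eta)\|\dot z\|_0\,\mu_{3/2}$.
Lemma \ref{lem-lin} with $\beta=3/2$ and data $(\hat G,H^1-H^0)$ gives
the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose $\eta$ small and then $\ve_0$ small. By Lemma \ref{lem-map},
$T_f$ is a contraction of $\Sigma$. Its fixed point satisfies
$\|z\|_1\le C\ve$ and $\nabla\cdot J(k,w)=0$. Since
$\nabla F(A)=A\nabla f(A)$, the relation $z=\nabla\varphi+G$ reads
\begin{equation}\label{clebsch}
kv=k_0\nabla\big(\varphi_0+\varphi+\tfrac12\chi F(A)\big)
-\tfrac12A_-\nabla k .
\end{equation}
Therefore
\begin{equation}\label{vort}
\curl(kv)=-\tfrac12\nabla A_-\times\nabla k,
\end{equation}
with right side zero on $\{A>b\}$. Now $w\cdot\nabla k=0$, and
$w\cdot\nabla A_-=|v|^2$ where $A<\infty$. So \eqref{red} holds. With
$q=(k/\varrho(A))^{1/2}$, Lemma \ref{lem-red} gives a solution of
\eqref{euler}, \eqref{slip}, \eqref{law}. Its Mach number depends only on
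$(k,w)$, so it is uniformly subsonic.

The bounds \eqref{loc} hold with $\beta=2$, by \eqref{bern} and the
bounds on $v,k,q$. The derivatives $\po_1k=-v\cdot\nabla k$ and
$\po_1q=-v\cdot\nabla q$ are integrable in $x_1$. Hence $k$ and $q$ have
upstream limits, and these are $C^{1,\ga}$. Thus $U$ is localized.
Streamlines of finite action come from upstream by Lemma
\ref{lem-action}, and $\curl w=0$ on $\{A=\infty\}$ by \eqref{vort}.

Now take any solution in the uniqueness class and put $z=w-w_0$, so
that $z\in\Sigma$. Let $\mathcal C$ be a small loop near a point of
finite action, and move it backward for a time $t\to\infty$. Its length
stays bounded by the proof of Lemma \ref{lem-action}, so the circulation
of $kv$ on it tends to zero. By \eqref{circ},
$\oint_{\mathcal C}kv\cdot dx=-\frac12\oint_{\mathcal C}A_-\,dk$. This is
\eqref{vort} on $\{A<\infty\}$. On $\{A=\infty\}$, \eqref{vort} holds by
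assumption. Hence $z-G$ is a curl-free field in $L^2(\Om)$. As $\Om$ is
simply connected, it is the gradient of an element of $\dot H^1(\Om)$.
Thus $z=T_fz$, and uniqueness follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-jet}]
{\bf Part 1.} Let $z\in\Sigma$, and let $\phi$ be any smooth function
with $\phi'$ compactly supported in $(0,\infty)$. By Lemma
\ref{lem-action}, $\phi(A)$ is bounded in $C^{1,\ga}(\R^3)$, and it is a
Lipschitz function of $z$ from $\|\cdot\|_0$ to $L^\infty$. Also
$\po_1\phi(A)=-v\cdot\nabla\phi(A)$ is integrable in $x_1$. Hence
\[
\bar A_z(y)=\lim_{x_1\to-\infty}A(x_1,y)\in[0,\infty]
\]
exists, and $\phi(\bar A_z)$ has the same two properties. The number
$\bar A_z(y)$ is the action of the trajectory with label $y$. So
$\bar A_z$ is continuous, takes all positive values, and tends to zero
at infinity. The area function
\[
\psi_z(\lambda)=|\{\bar A_z>\lambda\}|,\qquad0<\lambda<\infty,
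\]
is therefore finite and strictly decreasing. Set $\psi_z(0)=\infty$ and
$\psi_z(\infty)=0$.

{\bf Part 2.} Consider $z=0$. By interior analyticity \cite{morrey},
$\nabla\varphi_0$ is analytic in $\Om$, and for large $|x|$ it extends
holomorphically to a complex neighborhood of fixed width. The extension
is $O(|x|^{-2})$, because each component $\xi$ of $\nabla\varphi_0$ solves
the linear equation $\nabla\cdot(a_0\nabla\xi)=0$. The Gronwall argument
of Lemma \ref{lem-action} applies to complex initial points. It extends
$A$ boundedly and holomorphically to balls of fixed radius along any
streamline of finite action. Hence $\bar A_0$ is analytic where it is
finite.

Conservation of mass gives
$\int\bar A_0\,dy\le\int_\Om r|\nabla\varphi_0|^2dx<\infty$, so $\bar A_0$
is finite almost everywhere. It is not constant on any component of
$\{\bar A_0<\infty\}$: either it tends to infinity at a boundary point,
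or the component is the whole plane. So all its level sets are null, and
$\psi_0$ is a homeomorphism of $(0,\infty)$. The sets
$\{\lambda_1\le\bar A_0\le\lambda_2\}$ with
$0<\lambda_1<\lambda_2<\infty$ are compact. An analytic function has
finitely many critical values on a compact set \cite{ss}. Thus
\[
\mathcal E=\{\psi_0(\lambda):\ \lambda\in(0,\infty)
\text{ is a critical value of }\bar A_0\}
\]
is locally finite.

{\bf Part 3.} Choose a finite union $\Lambda\subset[b_0,b]$ of compact
intervals of regular values of $\bar A_0$, with $b_0>0$, such that $m'$
and $\hat\rho'$ are supported in $\psi_0(\operatorname{int}\Lambda)$. By
Part 1 and interpolation, $\phi(\bar A_z)$ is $C^1$ close to
$\phi(\bar A_0)$ if $\eta$ is small. Hence, for all $z\in\Sigma$, the set
$\{\bar A_z\in\Lambda\}$ is covered by finitely many fixed squares, in
each of which one partial derivative of $\bar A_z$ stays away from zero.
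Using $\bar A_z$ as a coordinate in these squares, we see that $\psi_z$
is bounded in $C^{1,\ga}(\Lambda)$ and depends continuously on $z$ in
$C^0(\Lambda)$. After decreasing $\eta$, the supports of $m'$ and
$\hat\rho'$ lie in $\psi_z(\operatorname{int}\Lambda)$.

It follows that $f_z=\ve\,m\circ\psi_z$ is admissible in Lemma
\ref{lem-map}, has $C^{1,\ga}$ norm $O(|\ve|)$, and depends continuously
on $z$ in $C^1$. For small $|\ve|$ the map $z\mapsto T_{f_z}z$ sends
$\Sigma$ to itself. To see that it is continuous, let $z_n\to z$ and
write $f_n=f_{z_n}$. Then $T_{f_n}z_n-T_{f_n}z\to0$ by Lemma
\ref{lem-map}. Also $T_{f_n}z\to T_{f_z}z$ in $L^2$, because the data
\eqref{GH} converge in $L^2$. Compactness of $\Sigma$ turns this into
convergence in $\|\cdot\|_0$.

Schauder's theorem gives a fixed point. As in the previous proof, with
$\varrho=\hat\rho\circ\psi_z$, it yields a localized subsonic flow with
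\[
M_\infty^2=M_0^2(1+\ve m(\sigma)),\qquad\rho_\infty=\hat\rho(\sigma),
\qquad\sigma(y)=\psi_z(\bar A_z(y)).
\]
For $s\in\psi_z(\Lambda)$ we have $|\{\sigma<s\}|=|\{\sigma\le s\}|=s$,
as for the function $\pi|y|^2$. On each complementary interval $m$ and
$\hat\rho$ are constant. This proves the equimeasurability.
\end{proof}

\section{Nonexistence of Classical Flows in a Sheared Stream}

The proof shows that bounded vorticity behind the body forces every
incoming streamline to pass it. This leaves no room for the body.

\begin{proof}[Proof of Theorem \ref{thm-none}]
Suppose $U$ exists, and put $\ell=L_+-L_-$. Let $O$ be the set of points
of the inlet $x_1=L_-$ whose streamline reaches the outlet $x_1=L_+$. By
transversality, $O$ is open and the passage time is $C^1$ on it. An
incoming streamline cannot leave through the inlet. By \eqref{slip} and
uniqueness for ordinary differential equations, it never touches $\po K$.

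Choose $R_0$ so that $K\subset\{|x'|<R_0\}$ and the inequalities in (1)
hold for $|x'|\ge R_0$. In that region streamlines are graphs over $x_1$
with slope at most $C$. Hence $O$ contains all points with
$|x'|>R_0+C\ell$. Moreover, for $R\ge R_0$,
\begin{equation}\label{confine}
\text{a streamline that meets }\{|x'|\le R\}\text{ stays in }
\{|x'|\le R+C\ell\}.
\end{equation}

{\bf Part 1.} We claim that $O$ is the whole inlet. Let $\Gamma$ be a
component of a level set of $P$ in the inlet. By (2) it is a $C^1$ curve,
and it is closed as a subset of the plane. It is not a loop, since a
loop would enclose a critical point. So $\Gamma$ is unbounded and meets
$O$. It suffices to show that an end point $y\in\Gamma$ of a bounded arc
$\Gamma'\subset\Gamma\cap O$ belongs to $O$.

The constant $p_0$ in \eqref{invariants} is at our disposal here. Take it
smaller than $P|_\Gamma$, so that $k$ equals a constant $k_\Gamma>0$ on
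$\Gamma$. Let $A_{01}$ be the action between inlet and outlet. By
\eqref{confine}, the exit points of $\Gamma'$ lie in a compact subset of
$\{x_1=L_+,\ k=k_\Gamma\}$, on which $g$ is continuous. By
\eqref{bracket}, $\{A_{01},k\}$ is bounded on $\Gamma'$. Since
$|\nabla_{x'}k|$ is bounded below there, the derivative of $A_{01}$ along
$\Gamma'$ is bounded. Hence so is $A_{01}$.

The passage time $t_*$ for the field $w$ satisfies
\[
(\ell-t_*)^2=\Big(\int_0^{t_*}v_1\,dt\Big)^2\le t_*A_{01},
\]
so $t_*$ is bounded on $\Gamma'$. If $y\notin O$, its streamline stays in
a compact set for all $t>0$ without reaching the outlet. Continuous
dependence then gives $t_*\to\infty$ at $y$. This contradiction proves
the claim.

{\bf Part 2.} Let $W$ be the union of the incoming streamlines. It is a
subset of $\Om$ and is relatively open in the slab
$[L_-,L_+]\times\R^2$. It is also closed. Indeed, the entry points of a
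convergent sequence in $W$ are bounded by \eqref{confine}, so a
subsequence of them converges to a point of $O$. The passage times are
then bounded, and the limit lies on the streamline of that point. Thus
$W$ is the whole slab, which is absurd because the slab contains $K$.
\end{proof}

\section{Rigidity of Streams with an Open Contour}

In this section $U$ is as in Theorem \ref{thm-open}. The open contour
yields one undisturbed stream surface, from which we proceed by unique
continuation. Let $a^{ij}=\delta_{ij}-u_iu_j/c^2$ and
\[
\DD z=(\curl z,\ a^{ij}\po_iz_j).
\]
The mass and momentum equations give $a^{ij}\po_iv_j=0$. Where $w_1>0$,
the vector product of $e_1$ with the second equation of \eqref{red} gives
\[
\curl(kv)=g\,rw-\frac{|v|^2}{2w_1}\,e_1\times\nabla k .
\]
Hence, under the bounds of Lemma \ref{lem-uc} below,
\begin{equation}\label{ineq}
|\DD v|\le C(|v|+|g|).
\end{equation}

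We need a Carleman estimate of the type of \cite{aks}. As it must be
uniform on unbounded sets, we include a proof. Norms without an index
are $L^2$ norms.

\begin{lemma}\label{lem-carl}
On an open set $W$, let $a$ be symmetric, uniformly positive and bounded
in $C^1$. Let $s>0$ be a $C^2$ function with $|\nabla s|$,
$|\nabla s|^{-1}$ and $|\nabla^2s|$ bounded. Put
$\Phi=\tau(\delta-s)^2/2$. For small $\delta$ and large $\tau$,
\[
\tau\|e^\Phi z\|^2\le C\|e^\Phi\DD z\|^2\qquad
\text{for }z\in H^1_0(W\cap\{s<\delta\};\R^3).
\]
\end{lemma}

\begin{proof}
We may assume that $V=e^\Phi z$ is $C^2$ with compact support. If
$b^{ij}_{lm}$ is bounded in $C^1$ and antisymmetric in $l,m$, then
\begin{equation}\label{null}
\Big|\int b^{ij}_{lm}\,\po_iV_l\,\po_jV_m\Big|\le C\|V\|\,\|\nabla V\|,
\end{equation}
because the integrand equals
$\frac12b^{ij}_{lm}\big(\po_i(V_l\po_jV_m)-\po_j(V_l\po_iV_m)\big)$. Up to
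an error $O(|\nabla V||\curl V|)$, the positive form
$a^{ij}a^{lm}\po_iV_l\po_jV_m$ equals
\[
(a^{il}\po_iV_l)^2+(a^{im}a^{jl}-a^{il}a^{jm})\,\po_iV_l\,\po_jV_m .
\]
By \eqref{null}, $\|\nabla V\|\le C(\|\DD V\|+\|V\|)$, and so
\begin{equation}\label{ell}
\|\nabla V\|\le C\big(\|e^\Phi\DD z\|+(1+\tau\delta)\|V\|\big).
\end{equation}

Write $(\xi,\xi')_a=a^{ij}\xi_i\xi'_j$,
$n=\nabla s/(\nabla s,\nabla s)_a$ and $N=an$, so that
$N\cdot\nabla s=1$. Define
\[
(\mathcal Sz)_j=n_j\,a^{il}\po_iz_l-N^l\po_jz_l .
\]
Then $|N\cdot\nabla z+\mathcal Sz|\le C|\DD z|$, and $\mathcal S$
commutes with multiplication by functions of $s$. Hence
\[
e^\Phi(N\cdot\nabla z+\mathcal Sz)=N\cdot\nabla V+(\mathcal SV-\Phi'V),
\]
where primes denote $d/ds$. Squaring gives
\[
C\|e^\Phi\DD z\|^2\ge2\int(N\cdot\nabla V,\mathcal SV)_a
-2\int\Phi'\,(N\cdot\nabla V,V)_a .
\]
The first integrand is $(N^ma^{il}-N^la^{im})N^j\po_iV_l\,\po_jV_m$, so
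\eqref{null} applies to it. Since $\Phi''=\tau$ and
$|\Phi'|\le\tau\delta$, integration by parts shows that the second term
is at least $\tau\int(V,V)_a-C\tau\delta\|V\|^2$. With \eqref{ell} we
obtain
\[
\tau\|V\|^2\le C\|e^\Phi\DD z\|^2+C(1+\tau\delta)\|V\|^2,
\]
and the last term is absorbed.
\end{proof}

Call a point $x\in\R\times\omega$ \emph{exposed} if the ray
$\{x-te_1:t\ge0\}$ lies in $\Om$. The exposed points form an open set.
Let $\ZZ$ be the set of exposed points on whose ray $U=U_\infty$. It is
relatively closed in the exposed set. By \eqref{bern}, the condition
$U=U_\infty$ on the ray is equivalent to $k>0$ and $v=0$ on it. By
\eqref{gode} and \eqref{vdecay}, $g=0$ on $\ZZ$.

\begin{lemma}\label{lem-uc}
Let $W$ be an open subset of a half cylinder $\{x_1<L,\ |x'|<L\}$, with
$\overline W\subset\Om\cap(\R\times\omega)$. Suppose that in $W$ the
functions $\rho,p,q,u_1$ lie between positive constants, $\sup M<1$,
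$\nabla U$ is bounded, and $|v|+|\nabla v|\le C\la x_1\ra^{-\beta}$. Let
$s\in C(\overline W)$ be as in Lemma \ref{lem-carl}, with
$w\cdot\nabla s\ge0$. If $\po W\cap\{s<\delta_1\}\subset\ZZ$ for some
$\delta_1>0$, then $W\cap\{s<\delta_2\}\subset\ZZ$ for some $\delta_2>0$.
\end{lemma}

\begin{proof}
Fix $\delta<\delta_1$ as in Lemma \ref{lem-carl} and put
$W_\delta=W\cap\{s<\delta\}$. The backward streamline $(t,Y(t))$ from
$x\in W_\delta$ either stays in $W_\delta$ down to $t_-=-\infty$, or
reaches $\ZZ$ at a first exit $t=t_-$. In both cases $g\to0$ as
$t\to t_-$. By \eqref{gode},
\[
|g(x)|\le C\int_{t_-}^{x_1}\la t\ra^{-\beta}|v(t,Y(t))|\,dt .
\]
Let $\zeta(s)$ be a smooth nonincreasing function, equal to $1$ for
$s\le\delta/2$ and to $0$ for $s\ge\delta$. The weight $\zeta e^\Phi$ does
not increase along streamlines, so it can be moved under the integral.
The maps between cross-sections have Jacobians between positive
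constants, since they preserve $rw_1dx'$. By the Cauchy--Schwarz
inequality, with norms over $W_\delta$,
\[
\|\zeta e^\Phi g\|^2\le C\|\zeta e^\Phi v\|^2
\int_{-\infty}^{L}\int_{-\infty}^{x_1}\la t\ra^{-2\beta}dt\,dx_1
\le C\|\zeta e^\Phi v\|^2 .
\]
The field $\zeta v$ is in $H^1(W_\delta)$ and vanishes continuously on
$\po W_\delta$, so it is in $H^1_0(W_\delta)$. Lemma \ref{lem-carl} and
\eqref{ineq} give
\[
\tau\|\zeta e^\Phi v\|^2\le C\|\zeta e^\Phi v\|^2
+Ce^{2\Phi(\delta/2)}\|v\|^2 .
\]
Letting $\tau\to\infty$, we get $v=0$ in $W_{\delta/2}$. Backward
streamlines from this set are then straight, and they either stay in it
or reach $\ZZ$. So $W_{\delta/2}\subset\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-open}]
Let $\omega_0$ be the set of $y\in\omega$ such that all exposed points
$(x_1,y)$ lie in $\ZZ$. It is relatively closed in $\omega$. We denote
open discs in $\R^2$ by $D_d(y)$.

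{\bf Part 1.} \emph{A tail of the open contour $\Gamma$ lies in
$\omega_0$.} If $y\in\Gamma$ and $|y|$ is large, \eqref{vdecay} keeps the
streamline with label $y$ within $C|y|^{1-\beta}$ of the line
$\R\times\{y\}$. Hence $A(y)\le C|y|^{1-2\beta}$. By Proposition
\ref{prop-nec}, $A$ is constant along this tail, so it is zero. Thus
$v=0$ on these streamlines.

{\bf Part 2.} \emph{If $D$ is open and $\{L\}\times D\subset\ZZ$, then
$D\subset\omega_0$.} Let $(t_0,y)$ be exposed, with $y\in D$ and $t_0>L$.
Choose $d>0$ so that $\overline{D_d(y)}\subset D$ and
$(-\infty,t_0+d]\times\overline{D_d(y)}\subset\Om$. Choose $\kappa$ with
$t_0+d-\kappa d^2<L$. The solid paraboloids
\[
\mathcal P_t=\{|x'-y|\le d,\ \ x_1+\kappa|x'-y|^2\le t\}
\]
lie in $\ZZ$ for $t\le L$, and this property is closed in $t\le t_0$.
Suppose it holds for some $t<t_0$. Put
\[
s=x_1+\kappa|x'-y|^2-t,\qquad W=\{|x'-y|<d,\ 0<s<\delta_1\}.
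\]
The set $W$ is bounded, and $U$ is close to $U_\infty$ on it if
$\delta_1<d$ is small. So $M<1$ and $w\cdot\nabla s>0$ on $\overline W$.
The lateral boundary of $W$ lies in $\{x_1<L\}$, hence in $\ZZ$. Lemma
\ref{lem-uc} allows us to increase $t$. Therefore
$(t_0,y)\in\mathcal P_{t_0}\subset\ZZ$.

{\bf Part 3.} \emph{Let $\overline{D_d(y)}\subset\omega$, and let $E$ be
an open set disjoint from this disc. If the part of $\po E$ in a
neighborhood of the closed disc lies in $\omega_0$, then
$E\cap D_{d+\delta}(y)\subset\omega_0$ for some $\delta>0$.}

Take $\delta_1\in(0,1)$ small and $L$ very negative, and put
\begin{gather*}
W=(-\infty,L+1)\times\big(E\cap D_{d+\delta_1}(y)\big),\\
s=(|x'-y|-d)\exp\Big(\kappa\int_{-\infty}^{x_1}\la t\ra^{-\beta}dt\Big)
+(x_1-L)_+^3 .
\end{gather*}
The bounds on $U$ required in Lemma \ref{lem-uc} follow from
\eqref{loc}, \eqref{vdecay} and $M_\infty<1$. Points of $\po W$ with
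$s<\delta_1$ have $x'\in\po E$, so they lie in $\ZZ$. For $x\in W$, the
radial segment from $x'$ to the disc meets $\po E$, where $v=0$. Hence
\[
|v(x)|\le C\la x_1\ra^{-\beta}(|x'-y|-d),
\]
and $w\cdot\nabla s\ge0$ if $\kappa$ is large. Lemma \ref{lem-uc} gives
$\{L\}\times(E\cap D_{d+\delta}(y))\subset\ZZ$ for some $\delta>0$, and
Part 2 applies.

{\bf Part 4.} Near a point of its tail, $\Gamma$ is a graph with two
sides. Take a small disc on one side that touches $\Gamma$, and let $E$
be the other side. By Parts 1 and 3, $\omega_0$ has interior points. If
its interior were not all of $\omega$, some disc in that interior, with
closure in $\omega$, would touch the boundary of the interior. Part 3,
with $E$ the exterior of the disc, excludes this. Hence
$\omega_0=\omega$.

Let $\mathcal N$ be the set of points of $\po\Om$ where $u$ is a nonzero
multiple of $e_1$. By \eqref{slip}, $\nu_1=0$ almost everywhere on
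$\mathcal N$. By the area formula, the projection of $\mathcal N$ to the
$x'$-plane is a null set. If a line $\R\times\{y\}$ with $y\in\omega$
meets $\po\Om$, its first point on $\po\Om$ belongs to $\mathcal N$, by
continuity of $u$. So almost all these lines lie in $\Om$, and
$\R\times\omega\subset\overline\Om$. A Lipschitz domain is the interior
of its closure. Thus every point of $\R\times\omega$ is exposed, and
$U=U_\infty$ there.
\end{proof}

\begin{remark}
Two questions remain open. Theorems \ref{thm-main} and \ref{thm-jet}
require a small variation of the upstream Mach number, and we do not know
whether jets with a large variation can pass a general body. Theorem
\ref{thm-none} concerns flows that are $C^1$ up to the body. It does not
exclude weak solutions with a persistent wake and unbounded vorticity,
which is what the formal expansions of \cite{lighthill,eh} suggest.
\end{remark}

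\begin{thebibliography}{99}

\bibitem{alber} H.-D. Alber, Existence of three-dimensional, steady,
inviscid, incompressible flows with nonvanishing vorticity,
\emph{Math. Ann.} 292 (1992), 493--528.

\bibitem{aks} N. Aronszajn, A. Krzywicki and J. Szarski, A unique
continuation theorem for exterior differential forms on Riemannian
manifolds, \emph{Ark. Mat.} 4 (1962), 417--453.

\bibitem{bers} L. Bers, Existence and uniqueness of a subsonic flow past
a given profile, \emph{Comm. Pure Appl. Math.} 7 (1954), 441--504.

\bibitem{cdxx} C. Chen, L. Du, C. Xie and Z. Xin, Two dimensional
subsonic Euler flows past a wall or a symmetric body, \emph{Arch. Ration.
Mech. Anal.} 221 (2016), 559--602.

\bibitem{cx} C. Chen and C. Xie, Three dimensional steady subsonic Euler
flows in bounded nozzles, \emph{J. Differential Equations} 256 (2014),
3684--3708.

\bibitem{chen} J. Chen, Subsonic flows for the full Euler equations in
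half plane, \emph{J. Hyperbolic Differ. Equ.} 6 (2009), 207--228.

\bibitem{cxz} J. Chen, Z. Xin and A. Zang, Subsonic flows past a profile
with a vortex line at the trailing edge, \emph{SIAM J. Math. Anal.} 54
(2022), 912--939.

\bibitem{darwin} C. Darwin, Note on hydrodynamics, \emph{Proc. Cambridge
Philos. Soc.} 49 (1953), 342--354.

\bibitem{do} G.-C. Dong and B. Ou, Subsonic flows around a body in space,
\emph{Comm. Partial Differential Equations} 18 (1993), 355--379.

\bibitem{eh} I. Eames and J. C. R. Hunt, Inviscid flow around bodies
moving in weak density gradients without buoyancy effects, \emph{J. Fluid
Mech.} 353 (1997), 331--355.

\bibitem{fg} R. Finn and D. Gilbarg, Three-dimensional subsonic flows,
and asymptotic estimates for elliptic partial differential equations,
\emph{Acta Math.} 98 (1957), 265--296.

\bibitem{lighthill} M. J. Lighthill, Drift, \emph{J. Fluid Mech.} 1
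(1956), 31--53.

\bibitem{lortz} D. Lortz, \"Uber die Existenz toroidaler
magnetohydrostatischer Gleichgewichte ohne Rotationstransformation,
\emph{Z. Angew. Math. Phys.} 21 (1970), 196--211.

\bibitem{morrey} C. B. Morrey, On the analyticity of the solutions of
analytic non-linear elliptic systems of partial differential equations I,
\emph{Amer. J. Math.} 80 (1958), 198--218.

\bibitem{mp} M. Munk and R. Prim, On the multiplicity of steady gas flows
having the same streamline pattern, \emph{Proc. Nat. Acad. Sci. U.S.A.}
33 (1947), 137--141.

\bibitem{shiffman} M. Shiffman, On the existence of subsonic flows of a
compressible fluid, \emph{J. Rational Mech. Anal.} 1 (1952), 605--652.

\bibitem{ss} J. Sou\v{c}ek and V. Sou\v{c}ek, Morse--Sard theorem for
real-analytic functions, \emph{Comment. Math. Univ. Carolinae} 13 (1972),
45--51.

\bibitem{www} D. Wang, T.-Y. Wang and W. Wang, Global three-dimensional
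subsonic Euler flows past an axisymmetric obstacle with large vorticity,
arXiv:2602.22598 (2026).

\end{thebibliography}

\end{document}
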